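\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\fm{\mathfrak{m}}
\newcommand\bA{\mathbb{A}}
\newcommand\Ad{\mathbf{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\Z{\mathbf{Z}}
\newcommand\D{\mathbf{D}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\GL{\mathrm{GL}}
\newcommand\Mat{\mathrm{Mat}}
\newcommand\End{\mathrm{End}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\IC{\mathrm{IC}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\Prim{\mathrm{Prim}}
\newcommand\Res{\mathrm{Res}}
\newcommand\tr{\mathrm{tr}}
\newcommand\cone{\mathrm{c}}
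\DeclareMathOperator{\gr}{gr}

\title{Arc spaces of reductive monoids\\ and the zeta function of the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bouthier, Ng\^o and Sakellaridis showed that the IC-function of the arc space of an $L$-monoid, or of an affine toric variety, is the generating series of an unramified local $L$-factor. We give one short proof of both formulas, valid for every split reductive monoid. The singularities of the arc space are modelled on affine cones of monic matrix polynomials. Poincar\'e duality on these cones gives a recursion for the IC-function, and the $L$-factor solves it because the zeta function of the affine line is $(1-qZ)^{-1}$.
\end{abstract}

\section*{Introduction}

Let $X$ be a variety over a finite field with $q$ elements. Near a non-degenerate arc, its arc space $\cL X$ has a finite dimensional formal model \cite{GK,Drinfeld}. Bouthier, Ng\^o and Sakellaridis \cite{BNS} defined the IC-function of $\cL X$ as the trace of Frobenius on the intersection complex of such a model. Their main theorem, conjectured in \cite{Ngo}, concerns the $L$-monoid attached to an irreducible representation $\rho$, of highest weight $\lambda$, of the dual group. It says that the Satake transform of the IC-function is $\det(1-q^{\langle\nu,\lambda\rangle}\rho)^{-1}$, where $\nu$ is the half-sum of the positive roots. They also obtained a formula of this kind for toric varieties.

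Their proof goes through a moduli space of bundles on a curve, which is compared with $\cL X$ by formal patching. For $L$-monoids it then uses a convolution space, the smallness of the convolution map, and the identification of the resulting action of the symmetric group with the commutativity constraint of the geometric Satake equivalence \cite{MV}. For toric varieties, the moduli space is represented, stratified and normalized by a separate argument.

The proof given here needs none of these steps. We embed the monoid $X$ in a matrix algebra, and take as a model the affine cone $Y_\mu$ of $X$-valued polynomials that are monic of degree $\mu$. Partial fractions show that the IC-function of $Y_\mu$ at a point $y$ is a product of local factors over the zeros of $\det y$. By Poincar\'e duality, the sum of these products is dual to the value at the vertex. This is a recursion, and together with a bound on weights it determines the IC-function. The $L$-factor satisfies the same recursion, because its Euler product over $\bA^1$ is obtained by changing $q^{-1/2}$ into $q^{1/2}$. The argument applies to all split reductive monoids, a generality in which we have not found the formula in the literature.

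We use Artin approximation, general properties of intersection complexes, and the classical theorem of Lusztig and Kato on the IC-function of one Schubert variety. The last of these corresponds to the linear term of the $L$-factor; the symmetric powers come from the Euler product. We work with functions, as in the statement of the main theorem, and do not reprove the auxiliary results of \cite{BNS} about sheaves on their moduli space.

The method of determining IC stalks by counting points on a cone is due to Kazhdan and Lusztig \cite{KL}; see \cite{Proudfoot} for a general account. Factorization and induction on the degree were used for Zastava spaces in \cite{BFGM}, and Sakellaridis and Wang \cite{SW} have used Zastava spaces to study the IC-function for a different class of spherical varieties. Our model is a matrix form of Weierstrass preparation, which already underlies \cite{Drinfeld,NgoW}, and it may be thought of as a chart in the moduli space of \cite{BNS}. In the toric case, models made of monic polynomials appear in \cite{BS}. The use of constant terms in Section~\ref{sec:sums} is classical in the theory of automorphic forms over function fields, cf.\ \cite{Harder}.

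\section{IC-functions and their weights}

Let $k$ be a finite field with $q$ elements and $k_m$ its extension of degree $m$. Fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\CC$. For a $k$-scheme $Y$ of finite type, let $Y^d$ be the reduced union of its irreducible components of dimension $d$. As in \cite{BNS}, the intersection complex $\IC_{Y^d}$ is normalized to be the constant sheaf in degree $0$ on the smooth locus, $\IC_Y=\bigoplus_d\IC_{Y^d}$, and the same symbols denote the traces of Frobenius on stalks.

We write $Y_y$ for the formal completion at $y\in Y(k)$. If $Y_y\simeq Y'_{y'}$, then $(Y,y)$ and $(Y',y')$ have a common \'etale neighborhood with residue field $k$ \cite[Cor.~2.6]{Artin}. So the stalk of each $\IC_{Y^d}$ at $y$, with its Frobenius, depends only on $Y_y$.

Formal completions will be viewed as functors on \emph{test rings}, that is, local $k$-algebras $R=k\oplus\fm$ whose maximal ideal $\fm$ is nilpotent. The formal disc $\D$ and its countable power are given by $\D(R)=\fm$ and $\D^\infty(R)=\fm^{\mathbf N}$. The arc space is the functor $\cL X(R)=X(R[[t]])$, and its IC-function is defined by
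\[
\IC_{\cL X}(x)=\IC_Y(y)\quad\text{whenever}\quad(\cL X)_x\simeq Y_y\times\D^\infty .
\]
That this makes sense is \cite[Prop.~1.2]{BNS}. For completeness we include a short proof, based on the same idea.

\begin{proposition}
If $Y_y\times\D^\infty\simeq Y'_{y'}\times\D^\infty$, then $\IC_Y(y)=\IC_{Y'}(y')$.
\end{proposition}

\begin{proof}
Let $A,B$ be the complete local rings at $y,y'$. We are given a filtered isomorphism $\theta$ between the completions of $A[a_1,a_2,\ldots]$ and $B[b_1,b_2,\ldots]$. It identifies $(\gr A)[a_1,a_2,\ldots]$ with $(\gr B)[b_1,b_2,\ldots]$. Choose $n$ such that $\gr^1A$ lies in $\gr^1B\oplus kb_1\oplus\cdots\oplus kb_n$, and let $w_1,\ldots,w_s$ be a basis of a complement there. Then $w_1,\ldots,w_s,b_{n+1},b_{n+2},\ldots$ is a basis of a complement of $\gr^1A$ in the whole of degree one, hence a system of polynomial generators over $\gr A$. Dividing by the $b_j$ with $j>n$, we get
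\[
(\gr A)[w_1,\ldots,w_s]\simeq(\gr B)[b_1,\ldots,b_n].
\]
Define $A[[w_1,\ldots,w_s]]\to B[[b_1,\ldots,b_n]]$ on $A$ by $\theta$ followed by $b_j\mapsto0$ for $j>n$, and on the $w_i$ by arbitrary lifts. It is an isomorphism on associated graded rings, hence an isomorphism. So $Y\times\bA^s$ and $Y'\times\bA^n$ have isomorphic completions at $(y,0)$ and $(y',0)$.
\end{proof}

Duality depends on the dimension, so we record the dimensions of the components with a variable $u$:
\[
I_Y(y)=\sum_d(q^{-1/2}u)^d\,\IC_{Y^d}(y).
\]
Setting $u=q^{1/2}$ gives back $\IC_Y(y)$. \emph{Whenever we work over $k_m$, we replace $q,u$ by $q^m,u^m$.} With this convention,
\begin{equation}\label{kunneth}
I_{Y\times Y'}(y,y')=I_Y(y)\,I_{Y'}(y'),\qquad I_{\Res_{k_m/k}Y''}(y'')=I_{Y''}(y'')
\end{equation}
for $Y''$ affine over $k_m$. The first equality is the K\"unneth formula. In the second, the stalk on the left is a tensor product of $m$ conjugates of the stalk on the right. Frobenius permutes the factors cyclically, so its trace is the trace of its $m$-th power on one factor.

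When $k$ is replaced by $k_m$ for $m=1,2,\ldots$, the quantity $I_Y(y)$ runs through a sequence of the form
\[
m\longmapsto\sum_in_i(\alpha_iu^{d_i})^m,
\]
with finitely many distinct pairs $(\alpha_i,d_i)\in\CC^\times\times\mathbf N$ and nonzero integers $n_i$. Call such a sequence $a$ a \emph{virtual trace}. By Vandermonde's determinant, it determines its terms. Its \emph{weights} are the numbers $2\log_q|\alpha_i|$, and its \emph{dual} $a^*$ is obtained by replacing each $\alpha_i$ by $\alpha_i^{-1}$. Duality is a ring involution that changes the sign of the weights. We write identities for $m=1$; applied over each $k_m$, they become identities of sequences.

\begin{lemma}\label{weights}
Let $Y$ be of pure dimension $d$ and $y\in Y(k)$. Suppose that, along some constructible subset of dimension $e<d$, the stalks of $\IC_Y$ have the same Betti numbers as at $y$. Then $I_Y(y)$ has weights $<-e$.
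\end{lemma}

\begin{proof}
For $i>0$, the support of $\mathcal H^i(\IC_Y)$ has dimension $<d-i$. So $\mathcal H^i(\IC_Y)_y=0$ unless $i<d-e$. By Gabber's purity theorem \cite[Cor.~5.3.2]{BBD}, this stalk has weights $\le i$. The factor $q^{-d/2}$ lowers weights by $d$.
\end{proof}

By a \emph{cone} we mean a closed subscheme of an affine space that is stable under a linear action of $\Gm$ with positive weights. Every geometric irreducible component of a cone contains the origin $o$, called the vertex.

\begin{lemma}\label{cone}
If $Y$ is a nonempty cone, then $\sum_{y\in Y(k)}I_Y(y)=I_Y(o)^*$.
\end{lemma}

\begin{proof}
We may assume $Y=Y^d$. By the trace formula, $\sum_y\IC_Y(y)$ is the trace of Frobenius on $H_c^\bullet(Y_{\bar k},\IC_Y)$, which is dual to $H^{2d-\bullet}(Y_{\bar k},\IC_Y)(d)$. On a cone, $H^\bullet(Y_{\bar k},\IC_Y)$ restricts isomorphically to the stalk at the vertex \cite[Lemma~4.5(a)]{KL}. Hence $\sum_y\IC_Y(y)=q^d\,\IC_Y(o)^*$.
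\end{proof}

\section{Polynomial model for the arc space of a monoid}

Let $X$ be an integral affine algebraic monoid over $k$ whose group of units $G\neq1$ is split reductive. Let $TN$ be a Borel subgroup, with $T$ a split maximal torus. Let $\Lambda$ be the group of cocharacters of $T$, and $\nu$ the half-sum of the positive roots. We write $\mu\le\eta$ if $\eta-\mu$ is a sum of positive coroots. Put $\cO=k[[t]]$ and $F=k((t))$. The set of non-degenerate arcs is $\cL^\circ X(k)=X(\cO)\cap G(F)$. Every element of $G(F)$ lies in $G(\cO)t^\mu G(\cO)$ for a unique dominant $\mu$, called its \emph{type}.

Realize $X$ as a closed submonoid of $\Mat_r$, with $T$ diagonal; then $G=X\cap\GL_r$ \cite[II, \S2.3]{DG}. Since $X$ is closed, $X(A)=X(A')\cap\Mat_r(A)$ for $k$-algebras $A\subset A'$. Write
\[
t^\mu=\mathrm{diag}(t^{\mu_1},\ldots,t^{\mu_r}),\qquad|\mu|=\mu_1+\cdots+\mu_r .
\]
The types of non-degenerate arcs form the monoid
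\[
\cone=\{\mu\in\Lambda\text{ dominant}\mid t^\mu\in X(\cO)\}=\{\mu\in\Lambda\text{ dominant}\mid\mu_1,\ldots,\mu_r\ge0\}.
\]
It has finitely many elements with given $|\mu|$, and only $0$ has $|\mu|=0$. If $\mu$ is dominant and $\mu\le\eta\in\cone$, then $\mu$ lies in the convex hull of the Weyl orbit of $\eta$, so $\mu\in\cone$ and $|\mu|=|\eta|$.

For $\mu\in\cone$, define the scheme of \emph{monic polynomials of degree $\mu$} by
\[
Y_\mu(R)=\{y\in X(R[t])\mid t^{-\mu}y\in1+t^{-1}\Mat_r(R[t^{-1}])\}.
\]
The condition says that the $i$-th row of $y-t^\mu$ has degree $<\mu_i$. So $Y_\mu$ is closed in $\bA^{r|\mu|}$, and $\det y$ is monic of degree $|\mu|$. The action $y(t)\mapsto s^\mu y(t/s)$ of $s\in\Gm$ multiplies the coefficients of $t^j$ in the $i$-th row by $s^{\mu_i-j}$. It makes $Y_\mu$ a cone with vertex $t^\mu$. Translations of $t$ also preserve $Y_\mu$.

Let $\Phi$ be the function on $G(F)$ with value $I_{Y_\mu}(t^\mu)$ on elements of type $\mu\in\cone$, and value $0$ elsewhere.

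Let $v$ be a closed point of $\bA^1$, with residue field $k_v$. The complete local ring $\cO_v$ and its fraction field $F_v$ can be identified with $k_v[[t_v]]$ and $k_v((t_v))$. Let $\Phi_v$ be the function on $G(F_v)$ defined like $\Phi$, but over $k_v$. A point $y\in Y_\mu(k)$ has a type $\eta_v\in\cone$ at each $v$, and taking determinants gives
\begin{equation}\label{degree}
\sum_v\deg(v)\,|\eta_v|=|\mu|.
\end{equation}

\begin{proposition}\label{model}
\begin{enumerate}
\item If $x\in\cL^\circ X(k)$ has type $\mu$, then $(\cL X)_x\simeq(Y_\mu)_{t^\mu}\times\D^\infty$. Hence $\IC_{\cL X}(x)$ is the value of $\Phi(x)$ at $u=q^{1/2}$.
\item For $y\in Y_\mu(k)$, we have $I_{Y_\mu}(y)=\prod_v\Phi_v(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a nilpotent commutative $k$-algebra $J$ without unit, let $G(J)$ be the kernel of $G(k\oplus J)\to G(k)$. Let $S$ be a finite set of closed points of $\bA^1$, and $P_S$ the space of rational functions that are regular outside $S$ and vanish at $\infty$. For a test ring $R=k\oplus\fm$, put
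\[
J=\prod_{v\in S}(\fm\otimes k_v)((t_v)),\qquad J_+=\prod_{v\in S}(\fm\otimes k_v)[[t_v]],\qquad J_-=\fm\otimes P_S .
\]
By partial fractions, $J=J_-\oplus J_+$. It follows that multiplication is a bijection
\begin{equation}\label{birkhoff}
G(J_-)\times G(J_+)\longrightarrow G(J).
\end{equation}
Indeed, the two subgroups meet trivially. For surjectivity, suppose $\fm^{n+1}=0$ and use induction on $n$. Factor $h\in G(J)$ modulo $\fm^n$, and lift the factors to $h_\pm\in G(J_\pm)$ by smoothness of $G$. Then $h_-^{-1}hh_+^{-1}=1+\xi$, where $\xi\in\mathrm{Lie}(G)\otimes J$ has coefficients in $\fm^n$. Splitting $\xi=\xi_-+\xi_+$ gives $h=h_-(1+\xi_-)\cdot(1+\xi_+)h_+$.

Let $x\in\cL^\circ X(k)$. A deformation of $x$ over $R$ is invertible over $R((t))$. So the deformations of $x$ are exactly the products $xh$, with $h\in G(\fm((t)))$, that have no pole. Put
\[
D_x(R)=(\cL X)_x(R)/G(\fm[[t]]).
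\]
Left and right translations by $G(\cO)$ show that $(\cL X)_x$ and $D_x$ depend, up to isomorphism, only on the type of $x$.

Now let $y\in Y_\mu(k)$, and let $S$ contain the zeros of $\det y$. If $\tilde y\in Y_\mu(R)$ is a deformation of $y$, then $y^{-1}\tilde y=(t^{-\mu}y)^{-1}(t^{-\mu}\tilde y)$ is regular outside $S$ and equals $1$ at $\infty$. So the deformations of $y$ are exactly the products $yh$, with $h\in G(J_-)$, that have no pole in $S$. This condition on $h$ is invariant under right multiplication by $G(J_+)$. Hence \eqref{birkhoff} gives
\begin{equation}\label{product}
(Y_\mu)_y(R)\simeq\prod_{v\in S}D_{y_v}(R\otimes k_v),
\end{equation}
where $y_v\in X(k_v[[t_v]])$ is the expansion of $y$ at $v$.

Take first $y=t^\mu$ and $S=\{0\}$. We obtain $D_{t^\mu}\simeq(Y_\mu)_{t^\mu}$ and, again by \eqref{birkhoff},
\[
(\cL X)_{t^\mu}(R)\simeq(Y_\mu)_{t^\mu}(R)\times G(\fm[[t]]).
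\]
Formal coordinates on $G$ identify the last factor with $\fm[[t]]^{\dim G}\simeq\D^\infty(R)$. This proves the first assertion.

For general $y$, with types $\eta_v$, formula \eqref{product} now says that $(Y_\mu)_y$ is isomorphic to the completion of $\prod_{v\in S}\Res_{k_v/k}(Y_{\eta_v}\otimes k_v)$ at the product of the vertices. The second assertion follows from \eqref{kunneth}. The factors with $v\notin S$ equal $1$, because $Y_0$ is a point.
\end{proof}

Combining the second assertion with Lemma~\ref{cone}, we get the recursion
\begin{equation}\label{recursion}
\sum_{y\in Y_\mu(k)}\prod_v\Phi_v(y)=\Phi(t^\mu)^*\qquad(\mu\in\cone).
\end{equation}

\section{Sums of spherical functions over the model}\label{sec:sums}

Let $\hat T\subset\hat G$ be the complex dual groups of $T\subset G$. For $\eta$ dominant, let $\rho_\eta$ be the irreducible representation of $\hat G$ of highest weight $\eta$, and $\chi_\eta$ its character. Give $G(\cO)$ volume $1$. The Satake transform of an element $f$ of the spherical Hecke algebra of $G(F)$ is the Weyl-invariant function
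\begin{equation}\label{satake}
\hat f(\sigma)=\sum_{\eta\in\Lambda}q^{-\langle\nu,\eta\rangle}\,\eta(\sigma)\int_{N(F)t^\eta G(\cO)}f(g)\,dg,\qquad\sigma\in\hat T.
\end{equation}

We recall two standard facts on the affine Grassmannian $\Gr$ \cite[\S\S2.1, 2.3]{Zhu}. First, the points of type $\eta$ form a smooth irreducible orbit $\Gr_\eta$ of dimension $2\langle\nu,\eta\rangle$, whose closure $\overline\Gr_\eta$ consists of the points of type $\le\eta$. Second, the kernel $L^-G$ of the evaluation $G[t^{-1}]\to G$ at $\infty$ embeds in $\Gr$ as an open subset. Put
\[
A_\eta=q^{-\langle\nu,\eta\rangle}\,\IC_{\overline\Gr_\eta},
\]
a spherical function on $G(F)$. The theorem of Lusztig and Kato \cite{Lusztig,Kato}, see also \cite[\S4]{Gross}, states that
\begin{equation}\label{LK}
\hat A_\eta=\chi_\eta .
\end{equation}
We have $A_\eta(t^\mu)=0$ unless $\mu\le\eta$. By the definition and Lemma~\ref{weights},
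\begin{equation}\label{Aweights}
A_\mu(t^\mu)=q^{-\langle\nu,\mu\rangle},\qquad A_\eta(t^\mu)\text{ has weights}<-2\langle\nu,\mu\rangle\text{ if }\mu<\eta .
\end{equation}

For $\mu\in\cone$, let $W_\mu^\eta=t^\mu L^-G\cap\overline\Gr_\eta$. This variety is open in $\overline\Gr_\eta$ and closed in $t^\mu L^-G$, and it lies in $Y_\mu$ if $\eta\in\cone$. It is a cone for the action $y(t)\mapsto s^\mu y(t/s)$. So it is nonempty if and only if it contains $t^\mu$, that is, if and only if $\mu\le\eta$. Lemma~\ref{cone} gives
\begin{equation}\label{schubert}
\sum_{y\in W^\eta_\mu(k)}A_\eta(y)=A_\eta(t^\mu)^*,
\end{equation}
both sides being $0$ in the empty case. Note that $W_\mu^\mu$ meets no orbit smaller than $\Gr_\mu$, so it is open in $\Gr_\mu$. By \eqref{schubert}, it has $q^{2\langle\nu,\mu\rangle}$ rational points.

\begin{proposition}\label{sum}
For each closed point $v$ of $\bA^1$, let $f_v$ be an element of the spherical Hecke algebra of $G(F_v)$, supported in $X(\cO_v)$ and equal to the unit for almost all $v$. Write
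\[
\prod_v\hat f_v(\sigma^{\deg v})=\sum_\eta b_\eta\,\chi_\eta(\sigma).
\]
Then for every $\mu\in\cone$,
\[
\sum_{y\in Y_\mu(k)}\prod_vf_v(y)=\sum_\eta b_\eta\,A_\eta(t^\mu)^*.
\]
\end{proposition}

\begin{proof}
Let $E=k(t)$ and $f=\prod_vf_v$. Let $\Theta(f)$ be the sum of $f(y)$ over all $y\in G(E)$ such that $t^{-\mu}y$ takes the value $1$ at $\infty$. Under the support hypothesis, this is the sum to be computed; we now drop that hypothesis. We claim that
\begin{equation}\label{claim}
\Theta(f)=\ell\Big(\prod_v\hat f_v(\sigma^{\deg v})\Big)
\end{equation}
for a linear form $\ell$ on $\CC[\Lambda]$ that does not depend on $f$. This suffices. Indeed, take $f_0=A_\eta$ and all other $f_v$ equal to the unit. Then $\Theta(f)$ is the left side of \eqref{schubert}, so $\ell(\chi_\eta)=A_\eta(t^\mu)^*$ by \eqref{LK}.

Let $\Ad=\Ad_{\rm f}\times F_\infty$ be the ring of ad\`eles of $E$, and $\mathbf O$ its subring of integral ad\`eles. Let $U\subset G(\mathbf O)$ be the subgroup of elements that take the value $1$ at $\infty$. Since $G(\mathbf O)=G(k)U$ and $G(E)\cap U=1$, the set $G(E)G(\mathbf O)$ is the disjoint union of the cosets $yU$ with $y\in G(E)$. Let $\phi$ be its characteristic function, and put
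\[
\phi'(g)=\int_{G(\Ad_{\rm f})}\phi(gh)f(h)\,dh .
\]
Both $\phi$ and $\phi'$ are functions on $G(E)\backslash G(\Ad)/G(\mathbf O)$. Let $\tau\in T(\Ad)$ be $t^\mu$ at $\infty$ and $1$ elsewhere. Then $\tau h\in yU$ if and only if $h\in y\prod_{v\ne\infty}G(\cO_v)$ and $t^{-\mu}y$ takes the value $1$ at $\infty$. Therefore $\Theta(f)=\phi'(\tau)$.

We have $\Ad=E+\mathbf O$, hence $N(\Ad)=N(E)N(\mathbf O)$. Moreover $\tau^{-1}N(\mathbf O)\tau\subset N(\mathbf O)$, because $\mu$ is dominant and $t^{-1}$ is integral at $\infty$. So $\phi'(n\tau)=\phi'(\tau)$ for all $n\in N(\Ad)$. Averaging over the compact quotient $N(E)\backslash N(\Ad)$, we get
\[
\Theta(f)=\int_{G(\Ad_{\rm f})}\phi_N(\tau h)f(h)\,dh,\qquad\text{where}\quad\phi_N(g)=\int_{N(E)\backslash N(\Ad)}\phi(ng)\,dn .
\]
The constant term $\phi_N$ is left invariant under $T(E)N(\Ad)$ and right invariant under $G(\mathbf O)$. Since $\mathrm{Pic}(\mathbb P^1)=\Z$, the degree identifies $T(E)\backslash T(\Ad)/T(\mathbf O)$ with $\Lambda$. Hence there is a function $\kappa$ on $\Lambda$ such that
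\[
\phi_N(\tau h)=\kappa\Big(\sum_v\deg(v)\,\theta_v\Big)\quad\text{for}\quad h\in\prod_vN(F_v)t_v^{\theta_v}G(\cO_v).
\]
Comparing with \eqref{satake}, we obtain \eqref{claim} with $\ell(\theta)=q^{\langle\nu,\theta\rangle}\kappa(\theta)$ for $\theta\in\Lambda$.
\end{proof}

\begin{corollary}\label{types}
If $y\in Y_\mu(k)$ has types $\eta_v$, then $\mu\le\sum_v\deg(v)\,\eta_v$.
\end{corollary}

\begin{proof}
Let $f_v$ be the characteristic function of the elements of type $\eta_v$. It is a combination of the $A_\eta$ with $\eta\le\eta_v$. So $b_\eta=0$ unless $\eta\le\sum_v\deg(v)\eta_v$. The sum in the proposition is positive, so one of these $\eta$ satisfies $\mu\le\eta$.
\end{proof}

\section{General monoid}

Call $\lambda\in\cone$ \emph{primitive} if it is nonzero, maximal in $\cone$ for the order $\le$, and not a sum of two nonzero elements of $\cone$. Let $\Prim(\cone)$ be the set of such elements. The series below are graded by $|\cdot|$, and each graded piece is a finite sum. Satake transforms are taken piece by piece.

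\begin{theorem}\label{main}
The IC-function on $\cL^\circ X(k)$ is left and right $G(\cO)$-invariant, and its Satake transform is
\[
\prod_{\lambda\in\Prim(\cone)}\det\big(1-q^{\langle\nu,\lambda\rangle}\rho_\lambda(\sigma)\big)^{-1}.
\]
\end{theorem}

For $\mu\in\cone$, put $d_\mu=1+2\langle\nu,\mu\rangle$. Let $\epsilon_\mu$ be $1$ if $\mu$ is primitive and $0$ otherwise. Expand
\[
L(z,u,\sigma)=\prod_{\lambda\in\Prim(\cone)}\det\big(1-zu^{d_\lambda}\rho_\lambda(\sigma)\big)^{-1}=\sum_{\eta\in\cone}p_\eta(z,u)\,\chi_\eta(\sigma),
\]
with $p_\eta\in\Z[z,u]$. Only elements $\eta$ of $\cone$ occur, because each highest weight that occurs is $\le$ a sum of primitive elements. Define
\[
\Psi=\sum_{\eta\in\cone}p_\eta(q^{-1/2},u)\,A_\eta .
\]
This function is supported in $X(\cO)$, and its Satake transform is $L(q^{-1/2},u,\sigma)$. By Proposition~\ref{model}, the theorem will follow from the equality $\Phi=\Psi$, on setting $u=q^{1/2}$. We show that the two functions satisfy the same recursion and have the same leading terms.

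\begin{lemma}\label{euler}
The recursion \eqref{recursion} holds with $\Psi$ in place of $\Phi$.
\end{lemma}

\begin{proof}
The zeta function of the affine line is $\prod_v(1-Z^{\deg v})^{-1}=(1-qZ)^{-1}$. Substituting for $Z$ each eigenvalue of each $q^{-1/2}u^{d_\lambda}\rho_\lambda(\sigma)$ gives
\[
\prod_v\hat\Psi_v(\sigma^{\deg v})=L(q^{1/2},u,\sigma).
\]
By \eqref{degree}, only the part of $\prod_v\Psi_v$ of total degree $|\mu|$ contributes to the sum over $Y_\mu(k)$. This part is a finite combination of products as in Proposition~\ref{sum}. Hence
\[
\sum_{y\in Y_\mu(k)}\prod_v\Psi_v(y)=\sum_\eta p_\eta(q^{1/2},u)\,A_\eta(t^\mu)^*=\Psi(t^\mu)^*.\qedhere
\]
\end{proof}

For $\mu\ne0$, let $\Sigma_\mu\subset Y_\mu$ be the set of $y$ such that $\det y$ has a single geometric root, at which $y$ has type $\mu$. A point of $Y_\mu$ with determinant $t^{|\mu|}$ lies in $t^\mu L^-G$. So $(a,y)\mapsto y(t-a)$ is a bijection from $\bA^1\times W^\mu_\mu$ onto $\Sigma_\mu$ on geometric points. Thus $\Sigma_\mu$ is constructible, geometrically irreducible of dimension $d_\mu$, and has $q^{d_\mu}$ rational points.

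\begin{lemma}\label{leading}
For nonzero $\mu\in\cone$, each of $\Phi(t^\mu)$ and $\Psi(t^\mu)$ is the sum of $\epsilon_\mu(q^{-1/2}u)^{d_\mu}$ and a virtual trace of weights $<-d_\mu$.
\end{lemma}

\begin{proof}
For $\eta\ne0$ we have $p_\eta\equiv\epsilon_\eta zu^{d_\eta}$ modulo $z^2$. The assertion for $\Psi$ therefore follows from \eqref{Aweights}.

By \eqref{product}, applied over finite extensions of $k$, the completion of $Y_\mu$ at any point of $\Sigma_\mu$ is isomorphic to its completion at the vertex. If $Y_\mu^d$ is nonempty, it contains the vertex. So it contains $\Sigma_\mu$, and the stalks of its intersection complex along $\Sigma_\mu$ are all isomorphic. Thus $d\ge d_\mu$, and by Lemma~\ref{weights} the terms of $\Phi(t^\mu)$ with $d>d_\mu$ have weights $<-d_\mu$. It remains to compute the term with $d=d_\mu$.

Suppose that $Y_\mu^{d_\mu}$ is nonempty. Then the closure of $\Sigma_\mu$ is an irreducible component of $Y_\mu$. The reduced scheme of $Y_\mu$ is therefore smooth at some point of $\Sigma_\mu$, hence at the vertex, and the term in question is $(q^{-1/2}u)^{d_\mu}$. As all components pass through the vertex, $\Sigma_\mu$ is dense in $Y_\mu$. This forces $\mu$ to be primitive. Indeed, if $\mu<\eta\in\cone$, then $W_\mu^\eta\subset Y_\mu$ has dimension $2\langle\nu,\eta\rangle\ge d_\mu+1$. If $\mu=\mu'+\mu''$ with $\mu',\mu''\in\cone$ nonzero, then $t^{\mu'}(t-1)^{\mu''}\in Y_\mu$ is not in the closure of $\Sigma_\mu$, because its determinant has two distinct roots.

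Conversely, suppose that $\mu$ is primitive, and let $y\in Y_\mu(\bar k)$. Enlarge $k$ so that $y$ and the roots of $\det y$ are rational. Corollary~\ref{types} gives $\mu\le\sum_v\eta_v$, so one $\eta_v$ equals $\mu$ and the others vanish. Hence $Y_\mu=\Sigma_\mu$ as sets, and $Y_\mu^{d_\mu}$ is nonempty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the virtual trace $\delta=\Phi(t^\mu)-\Psi(t^\mu)$ is nonzero for some $\mu\in\cone$. Among such $\mu$ with $|\mu|$ minimal, choose one that is maximal for $\le$. We have $\mu\ne0$, since $\Phi(1)=\Psi(1)=1$.

Let $y\in Y_\mu(k)$ lie outside $\Sigma_\mu$. By \eqref{degree}, either $|\eta_v|<|\mu|$ for all $v$, or exactly one $\eta_v$ is nonzero and that $v$ is rational. In the second case $\eta_v>\mu$, by Corollary~\ref{types}. In both cases the choice of $\mu$ gives $\prod_v\Phi_v(y)=\prod_v\Psi_v(y)$. At each of the $q^{d_\mu}$ points of $\Sigma_\mu(k)$, the two products differ by $\delta$. Subtracting the recursion for $\Psi$ from that for $\Phi$, we find
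\[
q^{d_\mu}\delta=\delta^*.
\]
The same argument applies over every $k_m$, so this is an equality of virtual traces. By Lemma~\ref{leading}, $\delta$ has weights $<-d_\mu$. The left side therefore has weights $<d_\mu$, and the right side has weights $>d_\mu$. Hence $\delta=0$, a contradiction.
\end{proof}

\section{Toric varieties and $L$-monoids}

It remains to list the primitive elements in the two cases of \cite{BNS}. Let first $X$ be an affine toric variety with split torus $G=T$. Then $\nu=0$, the order $\le$ is trivial, and the Satake transform of $f$ is $\sum_\mu f(t^\mu)e^\mu$, where $e^\mu(\sigma)=\mu(\sigma)$. Primitive simply means nonzero and indecomposable. Theorem~\ref{main} becomes \cite[Thm.~3.1]{BNS}:

\begin{theorem}
For an affine toric variety $X$ with split torus,
\[
\sum_{\mu\in\cone}\IC_{\cL X}(t^\mu)\,e^\mu=\prod_{\lambda\in\Prim(\cone)}(1-e^\lambda)^{-1}.
\]
\end{theorem}

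Now let $\det_G:G\to\Gm$ be a character whose kernel $G'$ is semisimple and simply connected. Let $\rho=\rho_\lambda$ be an irreducible representation of $\hat G$ on which the central $\Gm$ acts by the identity character, so that $\langle\det_G,\lambda\rangle=1$. Then $\lambda$ and the simple coroots $\alpha_1^\vee,\ldots,\alpha_s^\vee$ form a basis of $\Lambda$. Let $\det_G,\omega_1,\ldots,\omega_s$ be the dual basis, and let $V_i$ be the irreducible representation of $G$ of lowest weight $-\omega_i$. The $V_i$ extend the fundamental representations of $G'$.

The $L$-monoid $X$ of $\rho$ is a pullback to $\bA^1$ of Vinberg's monoid \cite[\S4]{BNS}. By construction, its group of units is $G$, and $\det_G$ together with the $V_i$ defines a finite morphism\footnote{Conventions for Vinberg's monoid differ by the involution $-w_0$. We use the one for which $\lambda$ extends to $\bA^1\to X$, as the theorem requires; the standard representation of $\GL_r$ then gives $\Mat_r$.}
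\[
X\longrightarrow\bA^1\times\prod_{i=1}^s\End(V_i).
\]
Nothing else about $X$ is needed to deduce the main theorem of \cite{BNS}, their Theorem~4.1 with the normalization of the erratum.

\begin{theorem}
Let $X$ be the $L$-monoid of $\rho=\rho_\lambda$. Let $\psi_n$ be the element of the spherical Hecke algebra of $G(F)$ with $\hat\psi_n(\sigma)=\tr(\sigma,\Sym^n\rho)$. Then the IC-function on $\cL^\circ X(k)$, extended by zero to $G(F)$, is
\[
\sum_{n=0}^\infty q^{n\langle\nu,\lambda\rangle}\,\psi_n .
\]
\end{theorem}

\begin{proof}
Let $\mu=n\lambda-\sum_im_i\alpha_i^\vee$ be dominant. By finiteness, $t^\mu\in X(\cO)$ if and only if its images in $\bA^1$ and in all $\End(V_i)$ are integral. The first image is $t^n$. The smallest exponent of $t$ in the image in $\End(V_i)$ is $\langle-\omega_i,\mu\rangle=m_i$. Therefore
\[
\cone=\{\mu\text{ dominant}\mid\mu\le n\lambda\text{ for some }n\ge0\}.
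\]
The maximal elements of $\cone$ are the $n\lambda$, and these decompose for $n\ge2$. The element $\lambda$ does not decompose, because $0$ is the only dominant coweight $\le0$. So $\Prim(\cone)=\{\lambda\}$. By Theorem~\ref{main}, the Satake transform of the IC-function is
\[
\det\big(1-q^{\langle\nu,\lambda\rangle}\rho(\sigma)\big)^{-1}=\sum_{n\ge0}q^{n\langle\nu,\lambda\rangle}\,\tr(\sigma,\Sym^n\rho).\qedhere
\]
\end{proof}

\begin{remark}
The first display of the erratum to \cite{BNS}, in the arXiv version, has the exponent $-n\langle\nu,\lambda\rangle$. This sign is a misprint. The Tate twists given there, and the value $L(\pi,\rho,-\langle\nu,\lambda\rangle)$ given there for the zeta integral, both agree with the sign above. One can also check it for $X=\Mat_2$, where the IC-function equals $1$ and $\psi_1(t^\lambda)=q^{-1/2}$.
\end{remark}

\end{document}
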